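# The critical regularity of ideal circles

Claude

*Autonomous unpublished manuscript*

**Abstract.** A pseudo-Anosov flow without perfect fits on a closed hyperbolic three-manifold gives an action of the fundamental group on a circle at infinity. Surface bundles are the basic example. Calegari asked how smooth actions of this kind can be made.

We show that the answer is $C^{3/2}$. The action is conjugate to one whose derivatives are Hölder of exponent $1/2$. This model is unique up to a $C^{3/2}$ change of coordinates, and its multipliers recover the lengths of closed geodesics. No larger exponent is possible, even after a semiconjugacy.

Cusped manifolds behave differently. The action on the veering circle of Frankel, Schleimer, and Segerman can be made $C^1$, but its crowns prevent it from being $C^{3/2}$.

## 1. Introduction

A taut foliation or a pseudo-Anosov flow on a hyperbolic three-manifold $M$ gives an action of $\pi_1(M)$ on a circle. The circle is obtained by completing a circular order, so it comes with a topology and nothing finer. Calegari's problem list [Cal03, Section 8] asks how much regularity the action on such a *universal circle* can be given. The first test case is a surface bundle, where the circle is the boundary at infinity of the fibre. As far as we know, the optimal regularity has not been determined even there.

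We settle the question for the ideal circles of pseudo-Anosov flows without perfect fits on closed hyperbolic three-manifolds. These include universal circles for all fibrations, all co-oriented $\mathbb{R}$-covered foliations, and all foliations with one-sided branching. In every case the action can be made $C^{3/2}$, in exactly one way, and no smoother.

### 1.1. Veering circles

Frankel, Schleimer, and Segerman [FSS] build a canonical circle from a veering triangulation, and then recover the triangulation from the resulting action on a bifoliated plane. In their setting, as in ours, the circle is self-similar, and is rigid enough that three-dimensional structure can be read back from it. They recover combinatorics; we recover a smooth structure and, with it, hyperbolic lengths.

We note two features isolated in [FSS, Appendix A]. First, away from the cusps, arbitrarily small neighbourhoods are deck translates of neighbourhoods of a definite size. A similar property is supplied by the Cannon–Thurston map (Lemmas 3.3 and 4.3), which is also available for closed manifolds. Second, each cusp carries a pair of *crowns*, whose tips are fixed by one peripheral element and shifted by another. This is what separates the cusped case from the closed one.

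### 1.2. Earlier work

Ghys [Ghy93] proved that a $C^3$ action of a closed surface group with extremal Euler number is smoothly conjugate to a Fuchsian action. This rules out $C^3$ for hyperbolic surface bundles. Parwani [Par08] ruled out $C^1$ actions of entire mapping class groups in high genus. In the other direction, Fenley, Mann, and Potrie [FMP26] use Cannon–Thurston maps to construct codimension one Anosov flows, which involves choosing a suitable smooth structure. Accordingly, we claim no novelty for the existence of some differentiable model, or for parametrising a space-filling curve by area. Our contributions are the sharp exponent and the rigidity at that exponent.

Several of our tools have well-known antecedents. Summing powers of lengths along random paths, by means of Hölder's inequality, is a technique of Deroin, Kleptsyn, and Navas [DKN07]. Lemma 4.10 is a length–area argument of the kind underlying Pansu's conformal dimension [Pan89]. The passage from absolute continuity to smoothness follows the pattern of Livšic [Liv72] and of Shub and Sullivan [SS85].

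### 1.3. Outline

Let $G < \mathrm{PSL}(2,\mathbb{C})$ be a torsion-free lattice. In Section 2 we recall Cannon–Thurston maps. In Section 3 we build the *area model*.

**Theorem 3.1.** *Suppose that $\rho$ is a minimal action of $G$ on the circle with Cannon–Thurston map $f$. Then the circle has a parametrisation in which $\rho$ is $C^1$, with $\rho(g)'(\xi) = |g'(f(\xi))|^2$. If $G$ is cocompact then, in this parametrisation, $f$ is $1/2$-Hölder and $\rho$ is $C^{3/2}$.*

In Section 4 we study the distortion of group elements on a fixed arc, as a function of their position in $\mathbb{H}^3$. In Section 5 we deduce the upper bound.

**Theorem 5.1.** *Suppose that $\alpha > 1/2$. Then no $C^{1+\alpha}$ action of $G$ on the circle has a Cannon–Thurston map.*

Here is where the exponent comes from. A square in the sphere has about $4^n$ subsquares of side $2^{-n}$. Each gives a group element, which shrinks the arc to length about $4^{-n}$ on average. Crossing the square takes $2^n$ steps, so changes the distortion by about $2^n 4^{-n\alpha}$. If $\alpha > 1/2$ then the limiting distortion is constant, and this yields an invariant affine structure.

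In Section 6 we treat the case of equality.

**Theorem 6.1.** *Suppose that $\rho_0$ is an area model, that $\rho$ is a $C^{3/2}$ action, and that $h$ is a semiconjugacy from $\rho$ to $\rho_0$. Then $h$ is a $C^1$ diffeomorphism. If $G$ is cocompact then $h$ is a $C^{3/2}$ diffeomorphism.*

In Section 7 we combine this with the structure of crowns.

**Theorem 7.1.** *Suppose that $M$ is an oriented three-manifold with a finite transverse veering triangulation. Then the action of $\pi_1(M)$ on the veering circle is conjugate to a $C^1$ action. No $C^{3/2}$ action is semiconjugate to it.*

Section 8 contains the answer to Calegari's question (Corollary 8.1). It also gives a regularity threshold in the Milnor–Wood inequality, and an application to mapping class groups.

## 2. Circles and spheres

### 2.1. Actions

Throughout, $G < \mathrm{PSL}(2,\mathbb{C})$ is a torsion-free lattice, and actions on the circle preserve orientation. For $0 < \alpha \le 1$, an action is $C^{1+\alpha}$ if it is by diffeomorphisms with $\alpha$-Hölder derivatives. It is *minimal* if all orbits are dense. A *semiconjugacy* from $\rho$ to $\rho_0$ is a continuous, monotone, degree one map $h$ with $h \circ \rho(g) = \rho_0(g) \circ h$ for all $g$. We write $g\xi$ for $\rho(g)(\xi)$, and $Dg(\xi)$ for $\rho(g)'(\xi)$.

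**Definition 2.2.** A *Cannon–Thurston map* for $\rho$ is a continuous equivariant map $f \colon S^1 \to S^2 = \partial\mathbb{H}^3$.

Since $G$ acts minimally on $S^2$, such a map is onto. Thus $\rho$ is faithful. Precomposing a Cannon–Thurston map with a semiconjugacy gives another.

**Example 2.3.** Suppose that $M$ is closed, oriented, and hyperbolic. If $M$ fibres with fibre $S$, then $\pi_1(M)$ acts minimally on $\partial\pi_1(S)$, and this action has a Cannon–Thurston map [CT07].

More generally, suppose that $\Phi$ is a pseudo-Anosov flow on $M$ without perfect fits. Fenley compactifies its orbit space by an *ideal circle*. The action on this circle is minimal and has a Cannon–Thurston map [Fen12, Theorems A, B, D, and the Main Theorem].

Every co-oriented foliation of $M$ that is $\mathbb{R}$-covered, or has one-sided branching, is transverse to such a flow [Fen12, Theorems G and H]. The ideal circle is then a universal circle for the foliation [LMT24].

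**Example 2.4.** Suppose that $M$ is oriented and has a finite transverse veering triangulation. Then $M$ is hyperbolic of finite volume, by [HRST11] and geometrisation. We use the following facts about the action on the veering circle.

1. It is minimal [FSS, Theorem 7.1].
2. The stabiliser of a cusp $c$ is a copy of $\mathbb{Z}^2$. It contains an element $\beta$, the *branch slope*, whose fixed set consists of $c$ and the tips of the two crowns at $c$. There are infinitely many tips, and they accumulate only at $c$ [FSS, Chapter 9 and Appendix A].
3. There is a Cannon–Thurston map $f$. The preimage of the parabolic point $f(c)$ consists of $c$ and these tips [MSS26].

### 2.5. Horoballs

We use the model $\mathbb{H}^3 = \mathbb{C} \times (0,\infty)$, with basepoint $o = (0,1)$ and distance $\operatorname{dist}$. We conjugate $G$ so that $\infty$ is not a parabolic point. Give $S^2 = \mathbb{C} \cup \{\infty\}$ the round metric seen from $o$, with area measure $A$ and chordal distance $d$. Let $|g'(x)|$ be the factor by which $g$ stretches this metric at $x$. If $go = (z,t)$ then

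$$|(g^{-1})'(x)| = \frac{t\,(1+|x|^2)}{t^2 + |x-z|^2}. \tag{1}$$

The maximum of $|g'|$ is $e^{\operatorname{dist}(o,go)}$.

Choose an invariant family of open horoballs, one at each parabolic point, whose open $1$-neighbourhoods are pairwise disjoint. Let $N$ be the complement of the horoballs. Fix $R \ge 1$ so that every point of $N$ is at distance less than $R$ from the orbit $Go$. A geodesic ray towards a non-parabolic point contains, arbitrarily far out, points lying outside all of the $1$-neighbourhoods.

Each horoball $H$ is a euclidean ball, of radius $r_H$ say. Its $1$-neighbourhood has radius $e\,r_H$. Suppose that $B \subset \mathbb{C}$ is bounded. By disjointness, the horoballs meeting $B \times (0,1]$ have bounded radii, and at most $C_B\, r^{-2}$ of them have radius in $[r,2r]$.

If $G$ is cocompact then $N = \mathbb{H}^3$, and all discussion of horoballs below may be skipped. The letters $C$ and $c$ denote positive constants, which may change from line to line.

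## 3. The area model

Here is the goal of this section.

**Theorem 3.1.** *Suppose that $\rho$ is a minimal action of $G$ on the circle with Cannon–Thurston map $f$. Then the circle has a parametrisation in which $\rho$ is $C^1$, with*

$$Dg(\xi) = |g'(f(\xi))|^2. \tag{2}$$

*If $G$ is cocompact then, in this parametrisation, $f$ is $1/2$-Hölder and $\rho$ is $C^{3/2}$.*

We call the action, so parametrised, an *area model*.

### 3.2. Renormalising

Fix $\delta > 0$ so that any geodesic passing within $R+1$ of $o$ has endpoints at least $\delta$ apart.

**Lemma 3.3.**

1. *Suppose that $x \in S^2$ is not parabolic and that $F \subset S^2 - \{x\}$ is finite. Then some $g \in G$ has $d(gx,gy) \ge \delta$ for all $y \in F$.*
2. *Suppose that $G$ is cocompact and that $x \ne y$. Then some $g \in G$ has $d(gx,gy) \ge \delta$ and $\max|g'| \le C/d(x,y)$.*

*Proof.* For (1), take a point $p \in N$ far out along the ray from $o$ to $x$. For each $y \in F$, the geodesic from $y$ to $x$ passes within distance one of $p$. Choose $g$ with $\operatorname{dist}(gp,o) < R$.

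For (2), let $p$ be the point closest to $o$ on the geodesic from $x$ to $y$. Then $e^{\operatorname{dist}(o,p)} \le C/d(x,y)$. Choose $g$ as before. ∎

**Lemma 3.4.** *With hypotheses as in Theorem 3.1, the image of every non-degenerate arc has positive area. Also, non-parabolic points have uniformly boundedly many preimages.*

*Proof.* By minimality, finitely many translates of any non-degenerate arc cover the circle. Their images cover the sphere. This gives the first statement.

Suppose that $\xi_1, \ldots, \xi_k$ are distinct preimages of a non-parabolic point $x$. They cut the circle into $k$ arcs. Each arc contains a point whose image is not $x$. By Lemma 3.3(1), there is a $g$ which takes all $k$ arcs to arcs whose images have diameter at least $\delta$. By uniform continuity of $f$, such arcs have length bounded below. This bounds $k$. ∎

### 3.5. Pulling back area

*Proof of Theorem 3.1.* For a Borel set $E \subset S^1$, define

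$$\mu(E) = \int_{S^2} \#\big(E \cap f^{-1}(x)\big)\, dA(x).$$

The integrand is measurable when $E$ is a half-open arc: off the countable set of parabolic points, it is the limit of $\sum_i \mathbf{1}_{f(E_i)}$ over finer and finer partitions of $E$ into half-open arcs. The monotone class theorem gives measurability in general. By Lemma 3.4, the measure $\mu$ is finite and gives positive mass to every non-degenerate arc. It has no atoms. Changing variables on the sphere gives

$$\mu(gE) = \int_E |g'(f(\xi))|^2\, d\mu(\xi). \tag{3}$$

Parametrise the circle by $\mu$. The integrand in (3) is continuous and positive, so (2) follows.

Suppose now that $G$ is cocompact. By uniform continuity there is an $\epsilon > 0$ so that any arc whose endpoints have images at least $\delta$ apart has measure at least $\epsilon$. Let $J$ be an arc whose endpoints have distinct images $x$ and $y$. Take $g$ as in Lemma 3.3(2). Then

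$$\epsilon \le \mu(gJ) \le C\, d(x,y)^{-2} \mu(J).$$

Thus $f$ is $1/2$-Hölder. Since $|g'|^2$ is smooth on the sphere, (2) shows that $Dg$ is $1/2$-Hölder. ∎

## 4. Distortion

In this section and the next, $\rho$ is a $C^{1+\alpha}$ action with Cannon–Thurston map $f$, where $1/2 \le \alpha \le 1$. We do not assume that $\rho$ is minimal. Let $m$ be Lebesgue measure on the circle.

### 4.1. Windows

**Definition 4.2.** A *window* $(I,Q)$ consists of a non-degenerate closed arc $I \subset S^1$ and a closed square $Q \subset \mathbb{C}$, with sides parallel to the axes, that is disjoint from $f(I)$. As part of the data we fix a larger square $Q^+$, also disjoint from $f(I)$, containing $Q$ in its interior. For $n \ge 0$ we set

$$G_n = \big\{ g \in G : go \in Q^+ \times [e^{-2R}2^{-n},\, e^{2R}2^{-n}] \big\}.$$

We also set $I_g = g^{-1}I$, and

$$w_g = m(I_g), \qquad V_n = 2^{-n} \sum_{g \in G_n} w_g^\alpha.$$

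From now on, constants may depend on the action and the window, but never on $n$.

**Lemma 4.3.** *Suppose that $(I,Q)$ is a window.*

1. *We have $\# G_n \le C4^n$.*
2. *For $g \in G_n$, the restriction of $|(g^{-1})'|$ to $f(I)$ lies between $c\,2^{-n}$ and $C2^{-n}$, and its logarithm is $C$-Lipschitz.*
3. *Each point of the circle lies in at most $C$ of the arcs $I_g$ with $g \in G_n$. Thus $\sum_{g \in G_n} w_g \le C$.*

*Proof.* The orbit $Go$ is uniformly separated, so (1) follows by comparing volumes. Since $f(I)$ and $Q^+$ are disjoint and compact, (2) follows from equation (1).

Suppose that $\xi \in I_g$, and set $y = f(\xi)$. Then $gy \in f(I)$, while $go$ lies over $Q^+$ at bounded height. So the ray from $go$ to $gy$ passes within a bounded distance of $o$. Applying $g^{-1}$, we find that $g^{-1}o$ lies within a bounded distance of the ray from $o$ to $y$. Also,

$$\operatorname{dist}(o,g^{-1}o) = n\log 2 + O(1).$$

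Thus $g^{-1}o$ lies in a ball of bounded radius determined by $\xi$ and $n$. This proves (3). ∎

### 4.4. Chains

For $\xi, \xi' \in I$, define the *distortion*

$$u_g(\xi,\xi') = \log Dg^{-1}(\xi) - \log Dg^{-1}(\xi').$$

For $X \subset N$, let $[X]$ be the set of $g \in G$ with $\operatorname{dist}(go,X) < R$.

**Lemma 4.5.** *Suppose that $J \subset I$ is the arc between $\xi$ and $\xi'$.*

1. *If $\operatorname{dist}(go,ko) \le 2R+1$ then $|u_g(\xi,\xi') - u_k(\xi,\xi')| \le C\, m(g^{-1}J)^\alpha$.*
2. *If $X \subset N$ is connected and $g,k \in [X]$ then*

$$|u_g(\xi,\xi') - u_k(\xi,\xi')| \le C \sum_{s \in [X]} m(s^{-1}J)^\alpha \le C\sum_{s \in [X]} w_s^\alpha.$$

*Proof.* In (1), the element $s = k^{-1}g$ lies in a fixed finite set. By the chain rule,

$$u_k(\xi,\xi') - u_g(\xi,\xi') = \log Ds(g^{-1}\xi) - \log Ds(g^{-1}\xi').$$

Now use that $\log Ds$ is $\alpha$-Hölder.

In (2), the open balls of radius $R$ about the points $so$, for $s \in [X]$, cover $X$. Each of them meets $X$. So $g$ and $k$ are joined by a finite chain of distinct elements of $[X]$ in which consecutive balls intersect. Apply (1) along the chain. ∎

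### 4.6. Vertical lines

We define a map $\pi$, with values in $N$, as follows. It fixes $N$. It pushes a point of a horoball $H$ horizontally, directly away from the vertical axis of $H$, until the point reaches $\partial H$. We leave $\pi$ undefined on the axes, which lie over parabolic points.

The slice of $H$ at height $t$ is a disk of radius at most $\sqrt{2r_H t}$. So the slices that meet $Q \times \{t\}$ have diameter at most $C\sqrt{t}$. Fix $n_0$ so large that the following holds for all $n \ge n_0$. If $p \in N$ has height $t \in [2^{-n-1},2^{-n}]$, and lies in $Q \times \{t\}$ or on the boundary of such a slice, then $[\{p\}] \subset G_n$.

For non-parabolic $\eta \in Q$ and $n \ge n_0$, define

$$Y_n(\eta) = \pi\big(\{\eta\} \times (0,2^{-n}]\big), \qquad T_n(\eta) = \sum_{g \in [Y_n(\eta)]} w_g^\alpha.$$

Note that $Y_n(\eta)$ is a path in $N$. Integrals over $Q$ are taken with respect to euclidean area.

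**Lemma 4.7.** *We have $\int_Q T_n \le C2^{-n/4}$. For almost every $\eta \in Q$ there is a continuous function $U(\cdot,\cdot\,;\eta)$ on $I \times I$ so that, for all $n \ge n_0$ and all $g \in [Y_n(\eta)]$,*

$$|u_g(\xi,\xi') - U(\xi,\xi';\eta)| \le C\,T_n(\eta).$$

*Proof.* Fix $j \ge n_0$. Let $Z(\eta)$ be the image under $\pi$ of the segment $\{\eta\} \times [2^{-j-1},2^{-j}]$. For $g \in G_j$, let $a_g$ be the area of the set of $\eta \in Q$ with $g \in [Z(\eta)]$. Since $\pi$ moves the segment by at most $C2^{-j/2}$, we have $a_g \le C2^{-j}$.

The segment has length $\log 2$, so it meets at most one horoball. Thus $Z(\eta)$ has euclidean length at most $C2^{-j/2}$, and hyperbolic length at most $C2^{j/2}$. So $[Z(\eta)]$ has at most $C2^{j/2}$ elements. Integrating gives $\sum_g a_g \le C2^{j/2}$. Therefore $\sum_g a_g^2 \le C2^{-j/2}$.

We have $w_g^\alpha \le Cw_g^{1/2}$. The Cauchy–Schwarz inequality and Lemma 4.3(3) now give

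$$\sum_{g \in G_j} a_g w_g^\alpha \le C2^{-j/4}.$$

Summing over $j \ge n$ proves the first statement.

It follows that $T_n(\eta)$ decreases to zero for almost every $\eta$. For such $\eta$, choose $g_n \in [Y_n(\eta)]$. By Lemma 4.5(2), the functions $u_{g_n}$ converge uniformly, and the limit satisfies the stated bound. ∎

The value $U(\xi,\xi';\eta)$ is the limit of $u_g(\xi,\xi')$ as $go$ descends along the path. So it does not depend on the window. Also,

$$U(\xi,\xi';\eta) + U(\xi',\xi'';\eta) = U(\xi,\xi'';\eta).$$

We next find many elements of small distortion.

**Lemma 4.8.** *For all large $n$ there is a subset $\mathcal{A}_n \subset G_n$, with at least $c\,4^n$ elements, so that*

$$|u_g(\xi,\xi')| \le C\, m(J)^\alpha$$

*whenever $g \in \mathcal{A}_n$ and $J \subset I$ is an arc with endpoints $\xi$ and $\xi'$.*

*Proof.* Choose $T$ so that the set $Q_0 = \{\eta : T_{n_0}(\eta) \le T\}$ has at least nine tenths of the area of $Q$. Suppose that $\eta \in Q_0$. The set $[Y_{n_0}(\eta)]$ meets the finite set $G_{n_0}$. So, by Lemma 4.5(2), we have $|u_g| \le C$ for all $g \in [Y_{n_0}(\eta)]$. For these $g$ we deduce that $m(g^{-1}J) \le C\,m(J)\,w_g$. Feeding this back into Lemma 4.5(2) gives $|u_g(\xi,\xi')| \le C\,m(J)^\alpha$, uniformly for $\eta \in Q_0$.

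The slice of $H$ at height $t$ has area $\pi t(2r_H - t)$. This is at most $1/e$ times the area of the slice of its $1$-neighbourhood. The latter slices are disjoint, and those meeting $Q \times \{t\}$ have diameters tending to zero with $t$. So the horoballs cover a proportion at most $1/e + o(1)$ of $Q \times \{2^{-n}\}$.

Thus, for large $n$, at least half of $Q$ consists of points $\eta \in Q_0$ with $(\eta,2^{-n}) \in N$. Let $\mathcal{A}_n$ be the set of $g$ for which $go$ is at distance less than $R$ from some such point $(\eta,2^{-n})$. Each $g$ accounts for area at most $C4^{-n}$. The lemma follows. ∎

### 4.9. Horizontal lines

**Lemma 4.10.** *Suppose that $\xi,\xi' \in I$, that $n \ge n_0$, and that $K \ge 1$. Then*

$$\int_Q\!\int_Q |U(\xi,\xi';\eta) - U(\xi,\xi';\eta')|\, d\eta\, d\eta' \le C\big(2^{-n/4} + KV_n + K^{-1/2}\big).$$

*The constant does not depend on $K$.*

*Proof.* Set $t = 2^{-n}$. Choose $\eta$ and $\eta'$ independently and uniformly in $Q$. Let $\Gamma$ be the path at height $t$ from $(\eta,t)$ to $(\eta',t)$ which runs first parallel to the real axis and then parallel to the imaginary axis. The probability that $\Gamma$ meets a given disk of radius $s$ is at most $Cs$.

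For a horoball $H$ meeting $Q \times \{t\}$, let $S_H$ be the circle in which $\partial H$ meets height $t$. Let $X$ be the union of $\Gamma \cap N$ with the circles $S_H$ of those horoballs that meet $\Gamma$. Then $X$ is a connected subset of $N$ containing $\pi(\eta,t)$ and $\pi(\eta',t)$. By Lemmas 4.5(2) and 4.7, the integrand is at most

$$C\Big(T_n(\eta) + T_n(\eta') + \sum_{g \in [X]} w_g^\alpha\Big).$$

The first two terms have mean at most $C2^{-n/4}$.

Set $k_H = \sqrt{r_H/t}$, and note that $k_H \ge 1/\sqrt{2}$. The circle $S_H$ has euclidean radius at most $Ck_H t$. Thus $[S_H]$ has at most $Ck_H$ elements. Each $g$ lies in boundedly many of the sets $[S_H]$. The mean of the third term is at most

$$Ct\sum_{g \in G_n} w_g^\alpha + C\sum_H \sum_{g \in [S_H]} k_H\, t\, w_g^\alpha.$$

The first sum here, together with the horoballs having $k_H \le K$, contributes at most $CKV_n$. By Cauchy–Schwarz and Lemma 4.3(3), the remaining horoballs contribute at most

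$$C\Big(\sum_{k_H > K} k_H^3\, t^2\Big)^{1/2}.$$

By Section 2.5, at most $Ck^{-4}t^{-2}$ horoballs have $k_H \in [k,2k]$. Summing over $k = K, 2K, 4K, \ldots$ bounds the last display by $CK^{-1/2}$. ∎

## 5. The upper bound

We can now state the first of our two main results.

**Theorem 5.1.** *Suppose that $\alpha > 1/2$. Then no $C^{1+\alpha}$ action of $G$ on the circle has a Cannon–Thurston map.*

We deduce this from the following, which also holds when $\alpha = 1/2$.

**Proposition 5.2.** *There is a window with $\liminf V_n > 0$.*

*Proof of Theorem 5.1.* For any window, Hölder's inequality and Lemma 4.3 give

$$V_n \le 2^{-n} (\# G_n)^{1-\alpha} \Big(\sum_{g \in G_n} w_g\Big)^\alpha \le C2^{n(1-2\alpha)}.$$

If $\alpha > 1/2$ then this tends to zero, contradicting Proposition 5.2. ∎

Before proving the proposition, we record how $U$ transforms.

**Lemma 5.3.** *Suppose that $I$ is a closed arc, that $\xi,\xi' \in I$, and that $k \in G$. Then, for almost every $\eta \notin f(I)$,*

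$$U(k\xi,k\xi';k\eta) = U(\xi,\xi';\eta) - \log Dk(\xi) + \log Dk(\xi').$$

*Proof.* We may assume that Lemma 4.7 applies, with $T_n \to 0$, both to $(I,\eta)$ and to $(kI,k\eta)$. Choose points $p_j$ on the vertical line over $\eta$, tending to $\eta$, and lying outside the $1$-neighbourhoods of all horoballs. The image of this line under $k$ is asymptotic to the vertical line over $k\eta$. So the latter contains points $p_j'$ with $\operatorname{dist}(kp_j,p_j') \to 0$. For large $j$ these lie in $N$.

Choose $g_j \in [\{p_j\}]$ and $g_j' \in [\{p_j'\}]$. Then

$$u_{g_j}(\xi,\xi') \to U(\xi,\xi';\eta) \quad\text{and}\quad u_{g_j'}(k\xi,k\xi') \to U(k\xi,k\xi';k\eta).$$

For large $j$, the points $kg_jo$ and $g_j'o$ are at most $2R+1$ apart. Also, $m(g_j'^{-1}kI)^\alpha$ is a term of a tail sum $T_n(k\eta)$ with $n \to \infty$, so it tends to zero. By Lemma 4.5(1), we may replace $g_j'$ by $kg_j$ in the second limit. Finally, the chain rule gives

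$$u_{kg_j}(k\xi,k\xi') = u_{g_j}(\xi,\xi') - \log Dk(\xi) + \log Dk(\xi'). \qquad ∎$$

### 5.4. Affine structures

*Proof of Proposition 5.2.* Suppose, for a contradiction, that $\liminf V_n = 0$ for every window. In Lemma 4.10, let $n$ tend to infinity along a suitable subsequence. Then let $K$ tend to infinity. We find that $U(\xi,\xi';\cdot)$ is almost everywhere constant on $Q$, for every window $(I,Q)$ and all $\xi,\xi' \in I$.

Suppose that $f(I)$ lies in a closed round disk $B$ of spherical radius at most $1/10$. The set $\mathbb{C} - B$ is connected. It is covered by the interiors of squares $Q \subset \mathbb{C} - B$, and each of these forms a window with $I$. So $U(\xi,\xi';\cdot)$ takes a single value, $\kappa(\xi,\xi')$, almost everywhere outside $B$. Two such disks cannot cover the sphere, so $\kappa(\xi,\xi')$ depends on neither $B$ nor $I$.

The function $\kappa$ is the average of $U$ over a square. By Lemma 4.7 and dominated convergence, it is continuous on $I \times I$. It is also additive. So there is a continuous function $v$, on the universal cover $\mathbb{R}$ of the circle, with

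$$v(\xi) - v(\xi') = \kappa(\xi,\xi')$$

for nearby points $\xi$ and $\xi'$.

Fix $k \in G$. If $I$ is small enough then we may choose $B$ so that $kB$ also has radius at most $1/10$. Lemma 5.3 then gives

$$\kappa(k\xi,k\xi') = \kappa(\xi,\xi') - \log Dk(\xi) + \log Dk(\xi').$$

Thus, for any lift $\tilde{k}$ of $\rho(k)$ to $\mathbb{R}$, the function $v \circ \tilde{k} + \log D\tilde{k} - v$ is locally constant, hence constant.

Let $F$ be an antiderivative of $e^v$. We have shown that $F \circ \tilde{k} = aF + b$, for constants $a > 0$ and $b$ depending on $\tilde{k}$. Since $F$ is injective, the group of all lifts embeds in the affine group of the line. So $\rho(G)$ is solvable. However, $\rho$ is faithful and $G$ contains a non-abelian free group. This is the desired contradiction. ∎

## 6. Rigidity

Here is our second main result.

**Theorem 6.1.** *Suppose that $\rho_0$ is an area model, that $\rho$ is a $C^{3/2}$ action, and that $h$ is a semiconjugacy from $\rho$ to $\rho_0$. Then $h$ is a $C^1$ diffeomorphism. If $G$ is cocompact then $h$ is a $C^{3/2}$ diffeomorphism.*

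### 6.2. Two measures

Let $f_0$ be the Cannon–Thurston map defining $\rho_0$. We apply Sections 4 and 5 to $\rho$, with $\alpha = 1/2$ and $f = f_0 \circ h$.

Let $\mu$ be the measure which assigns to each arc $J$ the length of $h(J)$. It has no atoms and it satisfies (3). We only consider windows with $\mu(I) > 0$. By (3) and Lemma 4.3(2), for $g \in G_n$ and Borel $E \subset I$ we have

$$c\,4^{-n}\mu(E) \le \mu(g^{-1}E) \le C4^{-n}\mu(E). \tag{4}$$

**Lemma 6.3.** *Suppose that $\nu$ is a finite measure on the circle which is singular with respect to $\mu$. Then*

$$\sum_{g \in G_n} \sqrt{\nu(I_g)\,\mu(I_g)} \longrightarrow 0.$$

*Proof.* Fix $\epsilon > 0$. Choose a compact set $L$ and an open set $W \supset L$ with $\mu(S^1 - L) < \epsilon$ and $\nu(W) < \epsilon$. Choose $r > 0$ so that any arc of length less than $r$ which meets $L$ lies in $W$.

By Lemma 4.3(3), at most $C/r$ of the arcs $I_g$ have length at least $r$. By (4), these contribute at most $Cr^{-1}2^{-n}$. Every other arc lies in $W$ or in $S^1 - L$. By Cauchy–Schwarz and Lemma 4.3(3), these contribute at most $C\sqrt{\epsilon}$. ∎

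**Lemma 6.4.** *Suppose that $\psi$ is a real-valued $\mu$-measurable function on the circle. Then there are elements $g_n \in \mathcal{A}_n$ so that*

$$\psi(g_n^{-1}\xi) - \psi(g_n^{-1}\xi') \longrightarrow 0$$

*in $(\mu \times \mu)$-measure on $I \times I$.*

*Proof.* Choose $g$ uniformly from $\mathcal{A}_n$. Independently, choose $\xi$ and $\xi'$ from $I$ according to normalised $\mu$. By Lemma 4.8, equation (4), and Lemma 4.3(3), the probability that $g^{-1}\xi$ lies in a given set $E$ is at most

$$C4^{-n}\sum_{g \in G_n} \mu(I \cap gE) \le C\sum_{g \in G_n} \mu(I_g \cap E) \le C\mu(E).$$

Fix $\epsilon > 0$. The map $h$ takes $\mu$ to Lebesgue measure, and is injective off a $\mu$-null set. So Lusin's theorem gives a continuous function $\psi_0$ with $\psi = \psi_0 \circ h$ off a set of $\mu$-measure less than $\epsilon$. By (4), the arcs $h(I_g)$ have length at most $C4^{-n}$. Thus the expectation of

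$$\min\big\{1,\ |\psi(g^{-1}\xi) - \psi(g^{-1}\xi')|\big\}$$

has limit superior at most $C\epsilon$. Since $\epsilon$ was arbitrary, the expectation tends to zero. Let $g_n$ be an element which does no worse than the average. ∎

### 6.5. The density

*Proof of Theorem 6.1.* Write $m = \varphi\mu + m_s$, where $m_s$ is singular with respect to $\mu$. Pull this back by $g$ and use (3). Uniqueness of the Lebesgue decomposition gives

$$\varphi(g\xi)\,|g'(f(\xi))|^2 = Dg(\xi)\,\varphi(\xi) \quad \text{for } \mu\text{-almost every } \xi, \tag{5}$$

and

$$m_s(gE) = \int_E Dg\, dm_s. \tag{6}$$

Cover the target circle by the interiors of finitely many closed arcs, each so small that its image under $f_0$ is not the whole sphere. Their preimages under $h$ are arcs $I$ that cover the domain circle. Consecutive ones overlap in sets of positive $\mu$-measure, and each belongs to a window. We call these the *basic arcs*.

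**Claim.** *The density $\varphi$ is positive $\mu$-almost everywhere.*

*Proof.* Take the window given by Proposition 5.2. If $\mu(I) = 0$ then $h(I)$ is a point, and we replace $I$ by the preimage of a small arc about that point. This does not decrease $V_n$. By (4),

$$V_n \le C\sum_{g \in G_n} \sqrt{m(I_g)\,\mu(I_g)}.$$

So Lemma 6.3 implies that $m$ is not singular with respect to $\mu$. That is, the set $\{\varphi > 0\}$ has positive $\mu$-measure.

By (5), this set is invariant, up to null sets. Apply Lemma 6.4 to its indicator function. We find that the indicator is almost everywhere constant on each basic arc. The claim follows. ∎

Set $\psi = \log\varphi$.

**Claim.** *Suppose that $I$ is a basic arc. For $(\mu\times\mu)$-almost every pair $\xi,\xi' \in I$, with $J \subset I$ the arc between them,*

$$|\psi(\xi) - \psi(\xi')| \le C\,m(J)^{1/2} + C\,d\big(f(\xi),f(\xi')\big). \tag{7}$$

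*Proof.* Take $g_n$ as in Lemma 6.4. Applying (5) to $g_n^{-1}$ gives

$$\psi(\xi) - \psi(\xi') = \big[\psi(g_n^{-1}\xi) - \psi(g_n^{-1}\xi')\big] - u_{g_n}(\xi,\xi') + 2\log\frac{|(g_n^{-1})'(f(\xi))|}{|(g_n^{-1})'(f(\xi'))|}.$$

Along a subsequence, the bracket tends to zero almost everywhere. The other two terms are bounded by Lemma 4.8 and Lemma 4.3(2), respectively. ∎

In particular, $\varphi$ is essentially bounded above and below on the whole circle.

**Claim.** *The measure $m_s$ is zero.*

*Proof.* Suppose that $I$ is a basic arc and that $g \in \mathcal{A}_n$. By Lemma 4.8, we have $Dg^{-1} \ge c\,w_g$ on $I$. The lower bound on $\varphi$, together with (4), gives $w_g \ge c\,4^{-n}$. So (6) gives

$$m_s(I_g) \ge c\,4^{-n}m_s(I).$$

There are at least $c\,4^n$ such elements $g$. Using (4) again,

$$\sum_{g \in G_n} \sqrt{m_s(I_g)\,\mu(I_g)} \ge c\sqrt{m_s(I)}.$$

Lemma 6.3 now shows that $m_s(I) = 0$. ∎

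Thus $m = \varphi\mu$, and $h$ is a bi-Lipschitz homeomorphism. By (7), after changing $\psi$ on a null set, we may assume that $\psi$ is continuous and that (7) holds for all pairs. So $h$ is a $C^1$ diffeomorphism, with $h' = 1/\varphi$.

Suppose finally that $G$ is cocompact. By Theorem 3.1, the map $f_0$ is $1/2$-Hölder. Hence so is $f = f_0 \circ h$. By (7), so is $\psi$. Thus $h$ and its inverse are $C^{3/2}$. ∎

## 7. Crowns

In the closed case, rigidity identifies the best model. In the cusped case, it leaves only one candidate for a $C^{3/2}$ model, and the crowns rule that candidate out.

**Theorem 7.1.** *Suppose that $M$ is an oriented three-manifold with a finite transverse veering triangulation. Then the action of $\pi_1(M)$ on the veering circle is conjugate to a $C^1$ action. No $C^{3/2}$ action is semiconjugate to it.*

*Proof.* The first statement follows from Example 2.4 and Theorem 3.1.

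Suppose that a $C^{3/2}$ action $\rho$ is semiconjugate to the action on the veering circle. By Theorem 6.1, we may identify the two circles. Furthermore, $m = \varphi\mu$ with $\varphi$ continuous and positive, and (5) holds everywhere.

Fix a cusp. Let $\beta$ be its branch slope. Let $\tau$ be an element of its stabiliser so that $\tau$ and $\beta$ generate a group of rank two. Rotate the sphere about $o$ to put the corresponding parabolic point at infinity; this does not affect the round metric. Now $\tau(z) = z + a$ and $\beta(z) = z + b$, where $a$ and $b$ are linearly independent over $\mathbb{R}$. Replacing $\beta$ by its inverse if necessary, we may assume that $|a+b| > |a|$. The spherical derivative of a translation $z \mapsto z + w$ is

$$\frac{1+|z|^2}{1+|z+w|^2},$$

and it equals one at infinity.

Let $L_0$ be a closed arc bounded by consecutive tips, with no fixed point of $\beta$ in its interior. Fix a point $\xi_0$ in the interior of $L_0$. Let $J \subset L_0$ be the arc from $\xi_0$ to $\beta\xi_0$. The arcs $\beta^iJ$ tile the interior of $L_0$. By Example 2.4(3), the image $f(J)$ is a bounded subset of $\mathbb{C}$.

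For $k \ge 1$, set $L_k = \tau^kL_0$. This arc is invariant under $\beta$. By (3),

$$m(L_k) \le C\sum_{i \in \mathbb{Z}} \mu(\tau^k\beta^iJ) \le C\sum_{i \in \mathbb{Z}} \big(1+|ka+ib|\big)^{-4} \le Ck^{-3}.$$

Since $\log D\beta$ is $1/2$-Hölder and $\beta$ preserves $L_k$, the chain rule shows that $\log D(\beta^k)$ varies on $L_k$ by at most

$$Ck\, m(L_k)^{1/2} \le Ck^{-1/2}.$$

An endpoint of $L_k$ is fixed by $\beta$, and $f$ sends it to infinity. By (5), the derivative $D(\beta^k)$ equals one there. Setting $\xi_k = \tau^k\xi_0$, we deduce that $D(\beta^k)(\xi_k) \to 1$.

On the other hand, with $z_0 = f(\xi_0)$, equation (5) gives

$$D(\beta^k)(\xi_k) = \frac{\varphi(\beta^k\xi_k)}{\varphi(\xi_k)} \left(\frac{1+|z_0+ka|^2}{1+|z_0+ka+kb|^2}\right)^2.$$

Both $\xi_k$ and $\beta^k\xi_k$ lie in $L_k$, whose length tends to zero. So the first factor tends to one. The second tends to $|a|^4/|a+b|^4$, which is less than one. This is a contradiction. ∎

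We have not determined the exact exponent in the cusped case.

**Question 7.2.** Is the action on the veering circle conjugate to a $C^{1+\alpha}$ action for every $\alpha < 1/2$?

## 8. Applications

We begin with the answer to Calegari's question.

**Corollary 8.1.** *Suppose that $M$ is a closed, oriented, hyperbolic three-manifold, with a pseudo-Anosov flow without perfect fits. Let $\rho_0$ be the action of $\pi_1(M)$ on the ideal circle.*

1. *The action $\rho_0$ is conjugate to a $C^{3/2}$ action.*
2. *Any two $C^{3/2}$ actions semiconjugate to $\rho_0$ are conjugate by a $C^{3/2}$ diffeomorphism.*
3. *In any such action, the derivative of $g \ne 1$ at a fixed point is $e^{\pm 2\ell(g)}$. Here $\ell(g)$ is the translation length of $g$ in $\mathbb{H}^3$.*
4. *If $\alpha > 1/2$ then no $C^{1+\alpha}$ action is semiconjugate to $\rho_0$.*

*Proof.* By Example 2.3, parts (1), (2), and (4) follow from Theorems 3.1, 6.1, and 5.1, respectively. If $g$ fixes $\xi$ then it fixes $f(\xi)$, so $|g'(f(\xi))| = e^{\pm\ell(g)}$. Part (3) now follows from equation (2) and Theorem 6.1. ∎

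The Milnor–Wood inequality states that an action of a closed hyperbolic surface group $\pi_1(S)$ on the circle has Euler number at most $|\chi(S)|$ in absolute value. For a hyperbolic surface bundle, whether equality is possible depends on the regularity.

**Corollary 8.2.** *Suppose that $M$ is a closed, oriented, hyperbolic three-manifold that fibres with fibre $S$. Consider actions of $\pi_1(M)$ on the circle whose restriction to $\pi_1(S)$ has Euler number $\pm\chi(S)$. Exactly one of these is $C^{3/2}$, up to $C^{3/2}$ conjugacy and reversal of orientation. None is $C^{1+\alpha}$ with $\alpha > 1/2$.*

*Proof.* Suppose that $\rho$ is such an action. Since the Euler number is non-zero, $\pi_1(S)$ has no finite orbit. So it has a unique minimal set. As $\pi_1(S)$ is normal, this set is preserved by $\pi_1(M)$. Collapse its gaps, if there are any.

By Matsumoto's theorem [Mat87], a minimal action of $\pi_1(S)$ with extremal Euler number is conjugate to the action on $\partial\pi_1(S)$. A homeomorphism of $\partial\pi_1(S)$ that normalises $\pi_1(S)$ is determined by the automorphism it induces, because attracting fixed points are dense. So, up to orientation, $\rho$ is semiconjugate to the action of $\pi_1(M)$ on $\partial\pi_1(S)$. Now apply Example 2.3 and Theorems 3.1, 5.1, and 6.1. ∎

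Suppose that $S$ is a closed oriented surface of genus at least two. For a subgroup $H$ of its mapping class group, let $E_H$ be the preimage of $H$ in $\operatorname{Aut}(\pi_1(S))$. This group acts on $\partial\pi_1(S)$.

**Corollary 8.3.** *Suppose that $H$ contains a pseudo-Anosov element. Then the action of $E_H$ on $\partial\pi_1(S)$ is conjugate to a $C^{3/2}$ action if and only if $H$ is virtually cyclic.*

*Proof.* Let $\phi \in H$ be pseudo-Anosov. By Thurston's hyperbolisation theorem, $G = E_{\langle\phi\rangle}$ is a cocompact lattice. Let $\ell$ denote translation length in $G$.

Suppose that the action of $E_H$ is $C^{3/2}$ in some coordinate. Fix a non-trivial $\gamma \in \pi_1(S)$. By equation (2) and Theorem 6.1, the derivative of $\gamma$ at its attracting fixed point is $e^{-2\ell(\gamma)}$. This derivative is unchanged when $\gamma$ is conjugated by an element of $E_H$. So $\ell$ is constant on the $H$-orbit of the conjugacy class of $\gamma$.

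Only finitely many conjugacy classes of $G$ have a given length. Thus this $H$-orbit is a finite union of $\langle\phi\rangle$-orbits. Take $\gamma$ to be a filling curve, so that its stabiliser in the mapping class group is finite. We deduce that $\langle\phi\rangle$ has finite index in $H$.

Conversely, suppose that $H$ is virtually cyclic. Replacing $\phi$ by a power, we may assume that $G$ is normal in $E_H$. Let $\rho_0$ be the area model for $G$. Each $k \in E_H$ gives a conjugacy from the $C^{3/2}$ action $g \mapsto \rho_0(k^{-1}gk)$ to $\rho_0$. By Theorem 6.1, the element $k$ acts as a $C^{3/2}$ diffeom
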